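\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\eps}{\varepsilon}

\title{On the growth of Betti numbers in non-normal $p$-adic analytic towers}
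\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We estimate the rational and mod $p$ Betti numbers of the covers attached to arbitrary open subgroups $H$ of a compact $p$-adic analytic group $G$. If the Lie algebra of $G$ is simple of dimension $d$, they agree with the value predicted by $L^2$-approximation up to $O([G:H]^{1-c/d})$, where $c>0$ is an absolute constant. This is optimal apart from the value of $c$. For $d=3$ we find the optimal error term for each individual $H$, up to an $\eps$ in the exponent. For general $G$ we obtain a power saving in all towers that satisfy a natural necessary condition.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Bergeron, Linnell, L\"uck and Sauer~\cite{BLLS}, following Harris~\cite{Harris} and Calegari--Emerton~\cite{CE}, determined the growth of Betti numbers along the principal congruence covers of a $p$-adic analytic tower, with a power-saving error term. Many covers of interest, such as those of type $\Gamma_0(p^i)$ or $\Gamma_1(p^i)$, are not normal and lie over no deep principal congruence cover. This paper proves a power saving for such covers, with coefficients in $\Q$ and in $\F_p$.

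\subsection{Global setup}
Fix a finite connected CW-complex $X$ and a homomorphism $\phi\colon\Gamma=\pi_1(X)\to\GL_N(\Z_p)$ with infinite image. Write $G$ for the closure of the image, $d$ for its dimension, $G_i$ for its congruence subgroup of level $p^i$, and $\overline X$ for the cover defined by $\ker\phi$. An open subgroup $H\le G$ defines a cover $X_H$ of degree $[G:H]$.

We assume throughout that \emph{$G$ has no nontrivial finite normal subgroup}. This can be arranged by replacing $X$ with $X_{G_2}$.

Let $R$ be $\Z_p$ or $\F_p$, and let $b_k(X_H;R)$ be the rank of $H_k(X_H;R)$. Let $\beta_k$ be the rank of the $R[[G]]$-module $H_k(R[[G]]\otimes_{\Z\Gamma}C_*(\overline X))$, normalized so that $R[[G]]$ has rank one. For $R=\Z_p$ these are the usual Betti number of $X_H$ and the $L^2$-Betti number of $\overline X$, see~\cite[\S2]{BLLS}. We study the error
\[
E_k(H)=\bigl|\,b_k(X_H;R)-\beta_k\,[G:H]\,\bigr|.
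\]
Theorems 1.1 and 1.4 of~\cite{BLLS} state that
\begin{equation}\label{eq:BLLS}
E_k(G_i)=O\bigl([G:G_i]^{1-1/d}\bigr).
\end{equation}

Let $\fL$ be the Lie algebra of $G$ over $\Q_p$, and put $\fg=\fL\cap\mathfrak{gl}_N(\Z_p)$. Fix $i_0\ge2$ such that $G_i=\exp(p^i\fg)$ for all $i\ge i_0$, and put $U=G_{i_0}$. Implied constants, and constants called $C$ or $c$, never depend on $H$.

\subsection{Growth of Betti numbers for arbitrary open subgroups}

\begin{thm}\label{T1}
\textup{(a)} If $\fL$ is simple, then for all open subgroups $H\le G$,
\[
b_k(X_H;R)=\beta_k\,[G:H]+O\bigl([G:H]^{1-\frac1{1000d}}\bigr).
\]
\textup{(b)} Suppose that $\fL$ is semisimple. Let $\ell(H)$ be the least $\ell\ge i_0$ such that $H\supset\exp(p^\ell(\fg\cap\fs))$ for some simple ideal $\fs$ of $\fL$. Then
\[
E_k(H)=O\bigl([G:H]\,p^{-\ell(H)/(1000d)}\bigr).
\]
\end{thm}

For no $G$ can the number $\frac1{1000d}$ in (a) be replaced by one larger than $\frac1d$, see Section~\ref{sec:lower}. So the saving has the right order of magnitude as a function of $d$. One may hope that $O([G:H]^{1-1/d+\eps})$ holds for all $H$ whenever $\fL$ is simple. We prove this for $d=3$, but not for larger $d$.

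For $R=\Z_p$, estimates of the form $o([G:H])$ come from Farber's approximation theorem~\cite{Farber}; see also~\cite{FL}. The power savings for non-normal subgroups known to us concern special groups and subgroups. The closest are Marshall's, for the subgroups $TG_i$ with $T$ the diagonal torus, in products of copies of $\SL_2(\Z_p)$~\cite{Marshall} and in $\SL_3(\Z_p)$~\cite{Marshall3}. For $R=\F_p$ we know of no earlier proof even of $o([G:H])$ in the generality of Theorem~\ref{T1}.

\subsection{The optimal error term in dimension three}
Let $\rho(H)$ be the least integer $\rho$ such that $p^\rho\alpha(\fg)\subset\log(H\cap U)$ for some automorphism $\alpha$ of $\fL$. If $G$ is open in $\SL_2(\Z_p)$, then up to a bounded error this is the least $\rho$ for which $H$ contains a $\GL_2(\Q_p)$-conjugate of $G_\rho$.

\begin{thm}\label{T2}
Suppose that $\fL$ is simple of dimension $3$. For every $\eps>0$ and all open $H\le G$,
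\[
E_k(H)=O\bigl([G:H]\,p^{-(1-\eps)\rho(H)}\bigr).
\]
In particular $E_k(H)=O([G:H]^{2/3+\eps})$. Conversely, each such $G$ arises from a complex $X$ with $E_2(H)\ge C^{-1}[G:H]\,p^{-\rho(H)}$ for all $H$.
\end{thm}

For the subgroups of type $\Gamma_0(p^i)$, $\Gamma_1(p^i)$ and $TG_i$, the errors are $O(p^{(1/2+\eps)i})$, $O(p^{(1+\eps)i})$ and $O(p^{(1+\eps)i})$ respectively. In the last case Marshall's bound for the underlying Iwasawa modules is essentially $p^{4i/3}$. Hu~\cite{Hu} lowered it to $ip^i$ for modules that carry an action of $\GL_2(\Q_p)$, as arithmetic ones do. Theorem~\ref{T2} needs no such action. It applies, for example, to non-arithmetic hyperbolic $3$-manifolds.

\subsection{Beyond semisimple groups}

\begin{thm}\label{T3}
Let $G$ be arbitrary. Let $L\le G$ be a closed subgroup of dimension $r$ whose Lie algebra contains no nonzero ideal of $\fL$. Put $\delta=1$ if $r=0$, and let $\delta$ be any number less than $2^{1-r}$ if $r\ge1$. Then for all $i$ and all open $H\le LG_i$,
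\[
E_k(H)=O\bigl([G:H]\,p^{-\delta i}\bigr).
\]
\end{thm}

The case $L=1$ contains~\eqref{eq:BLLS}. A descending chain of open subgroups with intersection $L$ is eventually inside each $LG_i$. Hence the normalized mod $p$ Betti numbers converge to $\beta_k$ along any such chain. The hypothesis on $L$ cannot be weakened, and for $r\le2$ no exponent larger than $\min(1,2^{1-r})$ holds in general.

\subsection{Twisted coefficients}

\begin{cor}\label{cor}
Let $\fL$ be simple and $R=\Z_p$. Let $V$ range over the absolutely irreducible continuous representations of $G$ with finite image, over finite extensions of $\Q_p$. Then
\[
\dim H_k(X;V)=\beta_k\dim V+O\bigl((\dim V)^{1-\frac1{1000d}}\bigr).
\]
If $G$ is open in the $\Q_p$-points of a split almost simple algebraic group, the same holds as $V$ ranges over the irreducible algebraic representations.
\end{cor}

For algebraic $V$, stronger bounds are due to Fu~\cite{Fu} for $\SL_2$, and to Zehavi~\cite{Zehavi} for symplectic groups and weights far from the walls. Guerrero S\'anchez and Souza~\cite{GS} conjecture a precise rate for all semisimple groups, which we do not reach.

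Our proofs compare the coinvariants of an Iwasawa module under $H$ with those under smaller subgroups, using conjugates of $H$. This idea is Marshall's~\cite{Marshall}. We use many conjugates at once, through a Vandermonde estimate of the kind found in Arsovski's work on the Kakeya problem~\cite{Arsovski}. We iterate it along stabilizers of characters, as in the orbit method~\cite{Howe}, until we reach a subgroup to which Harris' theorem applies.

\section{Coinvariants under conjugate subgroups}\label{sec:coinv}

\emph{Reduction to torsion modules.}
Put $\Lambda=R[[G]]$. We write $\dim$ for the rank over $R$, and $M_H$ for coinvariants. Let $M_k$ be the cokernel of the $k$-th differential of $\Lambda\otimes_{\Z\Gamma}C_*(\overline X)$, and let $r$ be the number of $(k-1)$-cells of $X$. Counting ranks as in~\cite[\S2]{BLLS} gives
\begin{align*}
b_k(X_H;R)&=\dim(M_k)_H+\dim(M_{k+1})_H-r[G:H],\\
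\beta_k&=\rank M_k+\rank M_{k+1}-r.
\end{align*}

Since $G$ has no nontrivial finite normal subgroup, $\F_p[[G]]$ is prime~\cite[Theorem~A]{AB}. By reduction mod $p$, so is $\Z_p[[G]]$. Inverting the nonzero elements of the Noetherian domain $R[[U]]$ turns $\Lambda$ into an Artinian ring $\mathcal Q$, which is therefore simple. If $\rank M_k=a/b$, it follows that $\mathcal Q\otimes_\Lambda M_k^b\cong\mathcal Q^a$. Clearing denominators gives maps $\Lambda^a\to M_k^b$ and $M_k^b\to\Lambda^a$ whose cokernels $T,T'$ are torsion over $R[[U]]$. Thus
\[
\bigl|b\dim(M_k)_H-a[G:H]\bigr|\le\dim T_H+\dim T'_H.
\]
Over $R[[U]]$, the module $T\oplus T'$ is a quotient of a finite sum of modules $R[[U]]/R[[U]]a_j$ with $a_j\ne0$. For $R=\Z_p$, dividing $a_j$ by a power of $p$ does not change the rank of the coinvariants, and that rank is at most their dimension mod $p$. We do the same for $M_{k+1}$. Letting $M$ be the direct sum of the resulting modules $\F_p[[U]]/\F_p[[U]]\bar a_j$, all with $\bar a_j\ne0$, we obtain
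\[
E_k(H)\le\dim M_{H\cap U}.
\]
From now on $M$ may be any finitely generated torsion $\F_p[[U]]$-module.

\smallskip
\emph{Reduction to Lie lattices.}
A \emph{lattice} is an open $\Z_p$-submodule of $\fg$. A \emph{Lie lattice} is a lattice closed under the bracket. Fix $\eps>0$, and choose $q=p^\kappa$ so large that
\[
(\kappa+1)(pd\kappa)^d\le q^\eps.
\]
Put $e=i_0+3\kappa$. If a lattice $\fs$ satisfies $[\fs,\fs]\subset p^{2-e}\fs$, then $\exp(p^e\fs)$ is a uniform subgroup of $U$~\cite[\S9.4]{DDMS}, and we set
\[
\psi(\fs)=\frac{\dim M_{\exp(p^e\fs)}}{[\fg:\fs]}.
\]
This function has the following properties.
\begin{enumerate}
\item[(P1)] If $\fs'\subset\fs$, then $\psi(\fs')\le\psi(\fs)\le[\fs:\fs']\,\psi(\fs')$. The first inequality is~\cite[Lemma~4.1]{BLLS}, applied along a subnormal series. The second is clear.
\item[(P2)] $\psi(\Ad(g)\fs)=\psi(\fs)$ for $g\in U$.
\item[(P3)] $\psi(p^m\fg)\le Cp^{-m}$. This is Harris' theorem~\cite[Theorem~2.1]{BLLS}.
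\item[(P4)] If $\fh$ is a Lie lattice, then $\psi$ is defined on all lattices between $q\fh$ and $q^{-1}\fh$. Moreover $Y\mapsto\exp(p^eY)$ induces an isomorphism from the additive group $q^{-1}\fh/q\fh$ onto a section of $U$. This follows from the Baker--Campbell--Hausdorff formula and the choice of $e$.
\end{enumerate}

The group $H\cap U$ is torsion-free and pro-$p$ of rank at most $d$. So it has a uniform subgroup of index bounded in terms of $p$ and $d$~\cite[Theorems~3.10 and~4.5]{DDMS}. The logarithm of that subgroup is a Lie lattice $\fh$, with $[\fg:\fh]\asymp[G:H]$ and
\begin{equation}\label{eq:red}
p^c\log(H\cap U)\subset\fh\subset\log(H\cap U),\qquad E_k(H)\le\dim M_{H\cap U}\le C[G:H]\,\psi(\fh).
\end{equation}
It remains to bound $\psi(\fh)$.

\smallskip
\emph{The basic inequality.}
We write $v$ for the $p$-adic valuation.

\begin{lem}\label{lem:ab}
Let $A=B\times W$ be a finite abelian group. Assume that $W\ne1$ is cyclic of order dividing $q$, and that $B$ is generated by $d$ elements and has exponent dividing $|W|$. Let $W_1\le W$ have order $p$, and let $\Pi$ be a finite-dimensional $\F_p[A]$-module. Suppose that $\dim\Pi^{B'}=f$ and $\dim\Pi^{B'W_1}=f_1$ for every complement $B'$ of $W$. Then
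\[
|B|\,(f-f_1)\le(pd\kappa)^d\dim\Pi.
\]
\end{lem}

\begin{proof}
Write $B$ as a product of cyclic groups $\langle b_j\rangle$ of order $q_j$, for $1\le j\le d$. Let $w$ generate $W$, and put $w_j=w^{|W|/q_j}$. Consider the tuples of integers $\mathbf i=(i_j)$ with $0\le i_j<q_j/(pd\kappa)$, ordered lexicographically. There are at least $|B|/(pd\kappa)^d$ of them. The space
\[
K_{\mathbf i}=\{x\in\Pi: b_jx=w_j^{i_j}x\text{ for all }j\}
\]
is the fixed space of a complement of $W$, so it has dimension $f$.

The element $\prod_j\prod_{0\le a<i_j}(b_j-w_j^a)$ kills $K_{\mathbf i'}$ for every $\mathbf i'<\mathbf i$. In $\F_p[W]$, the element $w^m-1$ is a unit times $(w-1)^{p^{v(m)}}$. So on $K_{\mathbf i}$ the product acts as a unit times $(w-1)^u$, where
\[
u=\sum_j\frac{|W|}{q_j}\sum_{a=1}^{i_j}p^{v(a)}\le\sum_j\frac{|W|}{q_j}\,\kappa\, i_j\le\frac{|W|}p.
\]
Since $(w-1)^{|W|/p}=w^{|W|/p}-1$, the intersection $K_{\mathbf i}\cap\sum_{\mathbf i'<\mathbf i}K_{\mathbf i'}$ is fixed by $W_1$. It therefore has dimension at most $f_1$. Each $K_{\mathbf i}$ thus adds at least $f-f_1$ to the dimension of the sum.
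\end{proof}

\begin{lem}\label{lem:step}
Let $\fh$ be a Lie lattice and let $\xi\in\fL^*$ satisfy $\xi(\fh)\subset\Z_p$. Let $\fw\subset\fg\cap q^{-1}\fh$ and $\fa\subset p^{i_0}\fg$ be submodules, and put $\ft=\fh+\fw$. Suppose that for all $Z\in\fa$,
\begin{equation}\label{eq:lin}
[Z,\fh]\subset\ft,\qquad[Z,\fw]\subset\fh,\qquad(\exp(\ad Z)-1-\ad Z)\,\ft\subset\fh.
\end{equation}
Put $\fr_l=\{Y\in\ft: p^l\xi(Y)\in\Z_p,\ p^l\xi([\fa,Y])\subset\Z_p\}$. Then
\[
\psi(\fh)\le q^\eps\max_{0\le l\le\kappa}p^{-l}\psi(\fr_l).
\]
\end{lem}

\begin{proof}
Let $\chi\colon\ft\to\Q_p/\Z_p$ be induced by $\xi$. Its image $\chi(\ft)=\chi(\fw)$ has order $p^{\kappa_0}\le q$, and is generated by $\chi(w)$ for some $w\in\fw$. The characters $\eta_Z=\chi\circ\ad Z$, for $Z\in\fa$, form a group. They vanish on $\fw$ and take values in $\chi(\ft)$. By~\eqref{eq:lin}, $\exp(\ad Z)$ preserves $\ft$ and
\[
\chi\circ\exp(\ad Z)=\chi+\eta_Z.
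\]
Put $\fs_l=\ker(p^l\chi)$. Then $\fh\subset\fs_0$ and $\fs_{\kappa_0}=\fr_{\kappa_0}=\ft$. All these lattices lie between $q\fh$ and $q^{-1}\fh$.

Let $l<\kappa_0$. Then $\ft/\fr_l=B\oplus W$, where $B=\fs_l/\fr_l$ and $W$ is generated by $w$. The group $W$ has order $p^{\kappa_0-l}$, and this number kills $B$. The characters $p^l\eta_Z$ separate the points of $B$, so they exhaust its dual. Hence the complements of $W$ are the images of the lattices $\ker p^l(\chi+\eta_Z)$, and these are conjugate to $\fs_l$. Adding $W_1$ gives $\ker p^{l+1}(\chi+\eta_Z)$, which is conjugate to $\fs_{l+1}$.

By (P2) and (P4), Lemma~\ref{lem:ab} applies to the dual of $M_{\exp(p^e\fr_l)}$. After division by $[\fg:\fr_l]$ it gives
\[
\psi(\fs_l)\le(pd\kappa)^d\,\psi(\fr_l)+p^{-1}\psi(\fs_{l+1}).
\]
Therefore $\psi(\fh)\le\psi(\fs_0)\le(pd\kappa)^d\sum_{l\le\kappa_0}p^{-l}\psi(\fr_l)$. The choice of $q$ finishes the proof.
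\end{proof}

\emph{Two ways of iterating it.}

\begin{prop}\label{prop:line}
Let $y\in\fg\setminus p\fg$ satisfy $[\fg,y]\not\subset\Z_py+p^c\fg$. Then
\[
\psi(\Z_py+p^n\fg)\le Cp^{-(1-\eps)n},
\]
where $C$ depends on $c$ but not on $y$ or $n$.
\end{prop}

\begin{proof}
For $0\le m\le n$, consider the Lie lattice $\fh_{m,n}=p^m\Z_py+p^n\fg$. We show that $\psi(\fh_{m,n})\le Cp^{-n+\eps(n-m)}$, by induction on $n-m$. If $n-m<2\kappa+2c+i_0$, this follows from (P1) and (P3).

Otherwise choose $x\in\fg$ with $[x,y]\in p^{c'}z+\Z_py$, where $c'<c$ and $y,z$ belong to a basis of $\fg$. Let $z^*$ be the coordinate function of $z$. Apply Lemma~\ref{lem:step} with
\[
\fa=p^{n-m-\kappa-c'}\Z_px,\qquad\fw=p^{n-\kappa}\Z_pz,\qquad\xi=p^{-n}z^*.
\]
The first two conditions in~\eqref{eq:lin} are immediate. The third holds because, for $Z\in\fa$ and $j\ge2$,
\[
\tfrac1{j!}(\ad Z)^j\,p^m\fg\subset p^{m+2(n-m-\kappa-c)-1}\fg\subset p^n\fg.
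\]
We find $\fr_l\subset\fh_{m+\kappa-l,\,n-l}$. By induction,
\[
q^\eps p^{-l}\psi(\fr_l)\le Cq^\eps p^{-l}p^{-(n-l)+\eps(n-m-\kappa)}=Cp^{-n+\eps(n-m)}.\qedhere
\]
\end{proof}

For the second iteration we pass to the dual. Let $\fg^*\subset\fL^*$ be the lattice dual to $\fg$, and write $Z\cdot\xi=\xi\circ\ad Z$. For a finitely generated submodule $\fm\subset\fL^*$, put
\[
\Psi(\fm)=\sup\{p^{-l}\psi(\fh): l\ge0,\ \fh\text{ a Lie lattice with }p^l\fm(\fh)\subset\Z_p\}.
\]
No Lie-theoretic condition is imposed on $\fm$. The number $\Psi(\fm)$ does not increase when $\fm$ is enlarged, and does not change when $\fg^*$ is added to $\fm$. For $c,t\ge0$, the definition and (P3) give
\begin{equation}\label{eq:Psi}
\Psi(p^c\fm)\le p^c\,\Psi(\fm),\qquad\Psi(p^{-t}\fg^*)\le Cp^{-t}.
\end{equation}

\begin{prop}\label{prop:transfer}
Let $\fn$ be an ideal of $\fg$ and let $0\le s\le\tau$ be integers. Let $\xi\in\fm$ satisfy $\xi(\fn)\subset p^{-\tau-s}\Z_p$. Then $\Psi(\fm)\le Cp^{\eps s}\,\Psi(\fm')$, where
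\[
\fm'=\{\mu\in\fm:\mu(\fn)\subset p^{-\tau}\Z_p\}+\Z_p\xi+p^\tau\fn\cdot\xi.
\]
The constant $C$ is independent of $\fm,\xi,s,\tau$.
\end{prop}

\begin{proof}
Put $n=\tau+s$, so that $n\le2\tau$. Let $\fh$ be a Lie lattice with $p^{l_0}\fm(\fh)\subset\Z_p$. For $l\ge l_0$ and $\tau\le\sigma\le n$, define
\[
\fh(l,\sigma)=\{Y\in\fh+p^\sigma\fn: p^l\xi(Y)\in\Z_p,\ p^l\xi([p^\sigma\fn,Y])\subset\Z_p\}.
\]
This lattice contains $p^n\fn$, and $\fh\subset\fh(l_0,n)$.

We check that it is a Lie lattice. By the Jacobi identity, the last condition in its definition cuts out a subalgebra $\mathfrak z$ of $\fg$. Since $2\sigma\ge n$, we have $p^\sigma\fn\subset\mathfrak z$. So $\mathfrak z\cap(\fh+p^\sigma\fn)=(\mathfrak z\cap\fh)+p^\sigma\fn$, and $p^l\xi$ is integral on all brackets of elements of this subalgebra.

Suppose that $\sigma-\kappa\ge\max(\tau+1,i_0)$. Apply Lemma~\ref{lem:step} to $\fh(l,\sigma)$ and the form $p^l\xi$, with
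\[
\fa=p^{\sigma-\kappa}\fn,\qquad\fw=\{Y\in\fa: qp^l\xi(Y)\in\Z_p\}.
\]
We have $q\fw\subset\fh(l,\sigma)$ and $[\fa,\fh(l,\sigma)]\subset\fw$. Since $2(\sigma-\kappa)-1\ge n$, both $[\fa,\fw]$ and $\frac1{j!}(\ad Z)^j\fg$, for $Z\in\fa$ and $j\ge2$, lie in $p^n\fn$. Thus~\eqref{eq:lin} holds. Moreover $\fr_{l'}\subset\fh(l+l',\sigma-\kappa)$. Hence, for some $l'\ge0$,
\[
p^{-l}\psi(\fh(l,\sigma))\le q^\eps p^{-(l+l')}\psi(\fh(l+l',\sigma-\kappa)).
\]

Start from $(l_0,n)$ and repeat this step as long as possible. After at most $s/\kappa$ steps we reach a pair $(l,\sigma)$ with $\sigma-\tau\le\kappa+i_0$. As $p^{\sigma-\tau}\fh(l,\sigma)\subset\fh(l,\tau)$, property (P1) gives
\[
p^{-l_0}\psi(\fh)\le Cp^{\eps s}p^{-l}\psi(\fh(l,\tau)).
\]
Finally, $p^l\fm'$ is integral on $\fh(l,\tau)$. So the right side is at most $Cp^{\eps s}\Psi(\fm')$.
\end{proof}

\section{Proof of Theorems~\ref{T1} and~\ref{T3}}

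\begin{proof}[Proof of Theorem~\ref{T3}]
Let $\fl$ be the intersection of $\fg$ with the Lie algebra of $L$, and let $F_0\subset\fg^*$ be its annihilator. We may assume $i\ge i_0$. The Lie lattice $\fh$ of~\eqref{eq:red} then lies in $\fl+p^i\fg$, so $\psi(\fh)\le\Psi(p^{-i}F_0)$. For $r=0$ we conclude by~\eqref{eq:Psi}.

Let $r\ge1$. Suppose that $F_j\supset F_0$ has corank at least $2$ in $\fg^*$. Its annihilator is a nonzero subspace of $\Q_p\fl$, hence not an ideal. So there is $\xi_j\in F_j$ such that $F_{j+1}=F_j+\fg\cdot\xi_j$ has larger rank than $F_j$. Proposition~\ref{prop:transfer}, with $\fn=\fg$, $\xi=p^{-2t}\xi_j$ and $s=\tau=t$, gives
\[
\Psi(p^{-2t}F_j)\le Cp^{\eps t}\,\Psi(p^{-t}F_{j+1}).
\]
After $j\le r-1$ steps the corank is at most one. Then $F_j\supset p^cy^\perp$ for some $y\in\fl\setminus p\fg$, where $y^\perp\subset\fg^*$ is the annihilator of $y$. The line $\Q_py$ is not an ideal, so Proposition~\ref{prop:line} gives $\Psi(p^{-t}y^\perp)\le Cp^{-(1-\eps)t}$. Taking $t=\lfloor2^{-j}i\rfloor$ and $\eps$ small proves the theorem.
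\end{proof}

This argument halves the exponent at every step. For simple Lie algebras, the next lemma allows a much more economical choice of steps.

\begin{lem}\label{lem:lie}
Let $\fs$ be a simple Lie algebra over $\Q_p$. Let $F_1\supset\dots\supset F_J$ be subspaces with
\[
\sum_j4^j\dim F_j\ge60\dim\fs.
\]
Then there are $\xi_j\in F_j$ and $\eta_{j,i}\in[\fs,\xi_j]$, for $1\le j\le J$ and $1\le i\le4^j$, such that only $0$ commutes with all the $\eta_{j,i}$.
\end{lem}

\begin{proof}
Write $\eta_{j,i}=[x_{j,i},\xi_j]$. The conclusion is a Zariski open condition on $(\xi_j,x_{j,i})$, so we may extend scalars to $\overline\Q_p$. Then $\fs$ splits into $f$ Galois conjugate simple ideals, and the projection of $F_j$ to each has dimension at least $\dim F_j/f$. The condition is an intersection of $f$ open conditions, one for each ideal. So we may assume that $\fs$ is simple over an algebraically closed field.

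The flags of given dimensions for which the lemma fails form a closed invariant subset of a projective variety. By Borel's fixed point theorem, we may assume that all $F_j$ are stable under a Borel subalgebra. Then each nonzero $F_j$ contains the highest root vector $x_\theta$.

We shall use that, if $(\xi,h,\xi')$ is an $\mathfrak{sl}_2$-triple, then $[\fs,\xi]$ contains $h$ and all positive eigenspaces of $\ad h$.

\smallskip
\emph{Small algebras.}
Suppose that $\dim[\fs,x_\theta]\le60$. This covers the exceptional types, where the largest value is $58$, and the classical algebras of matrix size less than $8$. The sum of $4^j$ over the nonzero $F_j$ is at least $60$. So we can take $\xi_j=x_\theta$ for these $j$, and let the $\eta_{j,i}$ span $[\fs,x_\theta]$. An element centralizing this space has degree $0$ for $\ad h$ and commutes with the positive eigenspaces. By the Killing form it also commutes with the negative ones. These eigenspaces together generate $\fs$, so the element is $0$.

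\smallskip
\emph{Classical algebras.}
Let $\fs$ be $\mathfrak{sl}(V)$, $\mathfrak{so}(V)$ or $\mathfrak{sp}(V)$, with $m=\dim V\ge8$ and upper triangular Borel subalgebra. Call $r$ admissible if $1\le r\le m/4$ and, in the orthogonal case, $r$ is even. Write $V=I_r\oplus V_r\oplus I_r'$, where $I_r$ and $I'_r$ are spanned by the first and the last $r$ basis vectors, and $V_r$ by the others. Let $h_r=\operatorname{diag}(1,0,-1)$ in this decomposition, and let $\fs_a(r)$ be the $a$-eigenspace of $\ad h_r$.

The space $\fs_2(r)$ is the upper right corner. An element of $\fs_1(r)$ has two blocks, $P\colon I_r'\to V_r$ and $P'\colon V_r\to I_r$. They are independent for $\mathfrak{sl}(V)$. In the other cases $P$ is arbitrary, and $P'$ is minus its adjoint.

Suppose that $\dim F_j>4rm$. By counting dimensions, $F_j$ contains some $Y\ne0$ supported in the middle block. For $Z\in\fs_1(r)$, the element $[Z,[Z,Y]]\in F_j$ is the corner matrix $-2P'YP$. These matrices include all elements of $\fs_2(r)$ of minimal nonzero rank, so $F_j\supset\fs_2(r)$.

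For the smallest admissible $r$, the space $\fs_2(r)$ is spanned by $x_\theta$. So for $F_j\ne0$ there is a largest admissible $r_j$ with $\fs_2(r_j)\subset F_j$, and
\[
r_j\ge\max\Bigl(1,\frac{\dim F_j}{4m}-2\Bigr)\ge\frac{\dim F_j}{12m}.
\]
Put $r_j=0$ and $\xi_j=0$ if $F_j=0$. The $r_j$ are non-increasing, and since $\dim\fs\ge m^2/3$,
\begin{equation}\label{eq:cover}
\sum_{j\ge2}4^jr_j\ge\frac{56\dim\fs}{12m}>m.
\end{equation}
For $F_j\neq0$, take $\xi_j\in\fs_2(r_j)$ with invertible corner. It lies in an $\mathfrak{sl}_2$-triple with $h_{r_j}$, so $[\fs,\xi_j]$ contains $h_{r_j}$ and $\fs_1(r_j)$.

Put $r=r_1$. Every map $P\colon I_r'\to V_r$ that factors through the coordinate projection onto $I'_{r_j}$ is the block of an element of $\fs_1(r)\cap\fs_1(r_j)$. By~\eqref{eq:cover}, we can choose the $\eta_{j,i}$ with $j\ge2$ of this form, so that the images of their blocks $P$ span $V_r$.

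For $j=1$ we take $h_r$ and three elements of $\fs_1(r)$ with blocks $P_0$, $P_0S$, $P_0S'$. Here $P_0$ is injective, and $S,S'$ generate the algebra $\operatorname{End}(I_r')$. For $\mathfrak{sl}(V)$ we also let one of these elements have a surjective block $P'$.

An element commuting with $h_r$ has the form $\operatorname{diag}(A,D,A')$. If it commutes with the other chosen elements, then $DP=PA'$ for all their blocks $P$. Using $P_0,P_0S,P_0S'$, we see that $A'$ commutes with $S$ and $S'$. So $A'$ is a scalar $a$, and then $D=a$ as well. For $\mathfrak{so}(V)$ and $\mathfrak{sp}(V)$ this forces $a=0$, and hence $A=0$. For $\mathfrak{sl}(V)$, the relation $AP'=P'D$ gives $A=a$, and the trace gives $a=0$.
\end{proof}

Now let $\fL$ be semisimple. For a simple ideal $\fs$, we identify $\fs^*$ with the space of forms on $\fL$ that vanish on the other simple ideals. We put $\fn=\fg\cap\fs$, and write $\fn^*\subset\fs^*$ for the dual lattice.

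\begin{prop}\label{prop:fill}
Let $t\ge1$. Let $\fm\subset\fs^*$ contain $\fn^*$ with finite index at least $p^{976\,t\dim\fs}$. Let $\fm_0$ be a finitely generated module of forms vanishing on $\fs$. Then
\[
\Psi(\fm+\fm_0)\le Cp^{960d\eps t}\,\Psi(p^{-t}\fn^*+\fm_0).
\]
\end{prop}

\begin{proof}
Put $d'=\dim\fs$, and let $J$ be minimal with $4^J\ge60d'$. Write $\fm=\bigoplus_i p^{-\lambda_i}\Z_p\mu_i$ for a basis $(\mu_i)$ of $\fn^*$. For $1\le j\le J$, let $F_j$ be the $\Z_p$-span of the $\mu_i$ with $\lambda_i\ge4^{j+1}t$.

We claim that $\sum_j4^j\rank F_j\ge60d'$. This is clear if $F_J\ne0$. Otherwise $\lambda_i\le16t\bigl(1+\sum_{j:\,\mu_i\in F_j}4^j\bigr)$ for each $i$. Summing over $i$ proves the claim, because $976=16\cdot61$.

Identify $\fs^*$ with $\fs$ by the Killing form, and apply Lemma~\ref{lem:lie}. The subspace $\fs\cdot\eta$ is the annihilator of the centralizer of $\eta$. After scaling, we obtain $\xi_j\in F_j$ and $\eta_{j,i}\in\fn\cdot\xi_j$ with
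\[
\sum_{j,i}\fn\cdot\eta_{j,i}\supset p^c\fn^*.
\]
By Nakayama's lemma, the same $c$ works for all flags congruent to $(F_j)$ modulo $p^{c+1}$. Flag varieties over $\Z_p$ are compact, so $c$ can be chosen independently of $\fm$ and $t$.

Starting with $\fm+\fm_0$, we apply Proposition~\ref{prop:transfer} repeatedly, with the ideal $\fn$. For $j=J,J-1,\dots,1$ in turn, we make the following applications.
\begin{itemize}
\item First take $\xi=p^{-4^{j+1}t}\xi_j$ and $s=\tau=2\cdot4^jt$. This adds $p^{-2\cdot4^jt}\,\fn\cdot\xi_j$ to the module.
\item Then, for $i=1,\dots,4^j$, take $s=t$, $\tau=(2\cdot4^j-i)t$ and $\xi=p^{-\tau-t}\eta_{j,i}$. This adds $p^{-t}\,\fn\cdot\eta_{j,i}$.
\end{itemize}
Each application keeps $\fm_0$ and all elements of the current module that lie in $p^{-\tau}\fn^*$. In round $j$ every $\tau$ is at least $4^jt$. Hence each $\xi$ is still in the module when it is needed, and no $p^{-t}\fn\cdot\eta_{j,i}$ is ever lost. The final module contains $p^{c-t}\fn^*+\fm_0$.

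The number of applications is bounded, and the values of $s$ add up to at most $4^{J+1}t\le960dt$. The proposition now follows from~\eqref{eq:Psi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Let $\fh$ be as in~\eqref{eq:red} and let $\fh^*\supset\fg^*$ be its dual lattice. Then $\psi(\fh)\le\Psi(\fh^*)$. We may assume that $[G:H]$ in (a), or $\ell=\ell(H)$ in (b), is large.

(a) Put $t=\lfloor\log_p[\fg:\fh]/(976d)\rfloor$. Proposition~\ref{prop:fill} and~\eqref{eq:Psi} give $\psi(\fh)\le Cp^{-(1-960d\eps)t}$. For small $\eps$ this is $O([G:H]^{-1/(1000d)})$.

(b) Let $\fs_j$ be the simple ideals and put $\fn_j=\fg\cap\fs_j$. Since $p^{\ell-1}\fn_j\not\subset\fh$, the forms $\mu\in\fh^*$ with $\mu(\fn_j)\subset p^{d-\ell}\Z_p$ form a subgroup of index at least $p^d$. These subgroups, at most $d$ in number, cannot cover $\fh^*$. So there is $\xi\in\fh^*$ with $\xi(\fn_j)=p^{-n_j}\Z_p$ and $n_j>\ell-d$ for all $j$. Let $\xi_j\in\fn_j^*\setminus p\fn_j^*$ be the component of $p^{n_j}\xi$ in $\fs_j^*$.

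Put $s=\lfloor(\ell-d)/2\rfloor$. For each $j$ in turn, apply Proposition~\ref{prop:transfer} to $\xi$, with $\fn=\fn_j$ and $\tau=n_j-s$. Each application keeps $\xi$ and the forms added for the other ideals. Adding $\bigoplus_j\fn_j^*$ costs only a constant factor, by~\eqref{eq:Psi}. We obtain
\[
\Psi(\fh^*)\le Cp^{d\eps s}\,\Psi\Bigl(\bigoplus_j\fm_j\Bigr),\qquad\fm_j=\fn_j^*+p^{-s}\,\fn_j\cdot\xi_j.
\]
Nonzero coadjoint orbits of $\fs_j$ have dimension at least $2$. By compactness it follows that $[\fm_j:\fn_j^*]\ge p^{\ell-c}$. Now apply Proposition~\ref{prop:fill} to each ideal in turn, with $t=\lfloor(\ell-c)/(976d)\rfloor$. The resulting module contains $p^{-t}\fg^*$. We conclude by~\eqref{eq:Psi}, again with $\eps$ small.
\end{proof}

\section{Proof of the upper bound in Theorem~\ref{T2}}

Let $\fL$ be simple of dimension $3$. Fix a volume form that takes unit values on the bases of $\fg$. It identifies $\bigwedge^2\fL$ with $\fL^*$, so the bracket becomes a bilinear form $Q$ on $\fL^*$. This form is symmetric and nondegenerate, and $\operatorname{Aut}(\fL)=\mathrm{SO}(Q)$. In a basis $y_1,y_2,y_3$ of $\fg$ of volume one,
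\[
[y_2,y_3]=\sum_jQ_{1j}y_j,\qquad[y_3,y_1]=\sum_jQ_{2j}y_j,\qquad[y_1,y_2]=\sum_jQ_{3j}y_j.
\]
The number $c_0=v(\det(Q_{ij}))$ does not depend on the basis.

Given a Lie lattice $\fh$, choose the basis so that $\fh$ has the basis $Y_i=p^{n_i}y_i$, with $n_1\le n_2\le n_3$. Define $\varrho=\varrho(\fh)\in\frac12\Z$ by $Q(\fh^*,\fh^*)\Z_p=p^{-2\varrho}\Z_p$, that is,
\[
2\varrho=\max_{i,j}\bigl(n_i+n_j-v(Q_{ij})\bigr).
\]
Some entry in the third column of $(Q_{ij})$ has valuation at most $c_0$. Hence $\varrho\le n_3\le2\varrho+c_0$.

The form $Q$ is integral on $p^{\lceil\varrho\rceil}\fh^*$. So this lattice lies in a lattice that is maximal among those on which $Q(x,x)$ is integral. All such maximal lattices are conjugate under $\mathrm O(Q)=\pm\mathrm{SO}(Q)$~\cite[91:2]{OMeara}. Dually, $\fh\supset p^{\lceil\varrho\rceil+c}\alpha(\fg)$ for some automorphism $\alpha$. For $\fh$ as in~\eqref{eq:red} it follows that $\rho(H)=\varrho(\fh)+O(1)$; the reverse inequality comes from the invariance of $Q$. Automorphisms preserve volume, so $[G:H]\le Cp^{3\rho(H)}$. Since $\eps$ is arbitrary, it suffices to prove
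\begin{equation}\label{eq:three}
\psi(\fh)\le Cp^{-\varrho+3\eps n_3}.
\end{equation}
Put $K=4\kappa+i_0+c_0$.

\smallskip
\emph{Finding a direction in which to conjugate.}
Assume that $\varrho\ge n_2+K$. We claim that there is $Z\in p^{i_0}\fg$ with
\begin{equation}\label{eq:Z}
[Z,Y]=q^{-1}\eta(Y)\,Y_3+DY\qquad(Y\in\fh),
\end{equation}
where $\eta\colon\fh\to\Z_p$ is onto, $\eta(Y_3)=0$, and $D\fh\subset p^{K-\kappa}\fh$.

Put $b_{ij}=p^{2\varrho-n_i-n_j}Q_{ij}\in\Z_p$ and $\sigma=n_1+n_2+n_3-2\varrho$. Then $[Y_2,Y_3]=p^\sigma\sum_jb_{1j}Y_j$, and similarly for the cyclic permutations. We have $v(b_{ij})\ge2K$ for $i,j\le2$, and some $b_{ij}$ is a unit. Let $u=\min(v(b_{13}),v(b_{23}))$.

If $u\le K$, take
\[
Z=p^{-u-\kappa-\sigma}Y_3=p^{2\varrho-n_1-n_2-u-\kappa}y_3\in p^{K-\kappa}\fg.
\]
Then~\eqref{eq:Z} holds with $\eta(Y_1)=p^{-u}b_{23}$ and $\eta(Y_2)=-p^{-u}b_{13}$.

If $u>K$, then $b_{33}$ is a unit. Take
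\[
Z=p^{-\kappa-\sigma}Y_2=p^{2\varrho-n_1-n_3-\kappa}y_2.
\]
Then~\eqref{eq:Z} holds with $\eta(Y_1)=-b_{33}$ and $\eta(Y_2)=0$. Using $n_3\ge\varrho\ge n_2+K$, we see that each $Q_{j3}$ has valuation at least $K+n_1+n_3-2\varrho$. So $2\varrho-n_1-n_3\ge K-c_0$, and $Z\in p^{i_0}\fg$. This proves the claim.

\smallskip
\emph{The iteration.}
Still assuming $\varrho\ge n_2+K$, apply Lemma~\ref{lem:step} with $\fa=\Z_pZ$ and $\fw=q^{-1}\Z_pY_3$, and with $\xi$ the coordinate function of $Y_3$. By~\eqref{eq:Z} we have $(\ad Z)\fh\subset\fh+\fw$, while $(\ad Z)\fw$ and $(\ad Z)^2\fh$ lie in $p^{K-2\kappa}\fh$. As $K\ge4\kappa+2$ and $v(j!)\le j-1$, condition~\eqref{eq:lin} follows. Using $n_3\ge n_2+2\kappa$, we find
\[
\fr_l=\{Y\in\fh:\eta(Y)\in p^{\kappa-l}\Z_p\}+p^{-l}\Z_pY_3=\{Y\in\fh: p^l[Z,Y]\in\fh\}+p^{n_3-l}\fg.
\]
The second expression is the sum of a subalgebra and an ideal, so $\fr_l$ is a Lie lattice. The first shows that its invariants satisfy
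\[
n_3'=n_3-l,\qquad n_1'+n_2'=n_1+n_2+\kappa-l.
\]
Also $\varrho'\ge\varrho-l$, because $\fr_l\subset p^{-l}\fh$.

Each such step lowers $n_3-n_1-n_2$ by $\kappa$. This quantity lies in $[-n_3,n_3]$, and $n_3$ never increases. So after at most $2n_3/\kappa$ steps, possibly none, we reach a Lie lattice $\fh'$ and an integer $l\ge0$ with
\[
\psi(\fh)\le p^{2\eps n_3}p^{-l}\psi(\fh'),\qquad\varrho-l-K\le\varrho'-K<n_2'\le n_3.
\]
Now $\fh'\subset\Z_py_1'+p^{n_2'}\fg$, where $y_1'$ is the first vector of a basis adapted to $\fh'$. No line of $\fL$ is an ideal. By compactness, Proposition~\ref{prop:line} therefore applies with a uniform $c$, and gives $\psi(\fh')\le Cp^{-n_2'+\eps n_3}$. This proves~\eqref{eq:three}.\qed

\section{Proof of Corollary~\ref{cor}}

Regard $V$ as a right module. The first reduction of Section~\ref{sec:coinv} works with $V\otimes_\Lambda-$ in place of coinvariants. It bounds the error by $\sum_j\dim V/Va_j$, for fixed $a_j\in\Z_p[[U]]$ not divisible by $p$.

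Suppose that a representation $V'$ of $U$ has a stable lattice whose reduction is a quotient of the permutation module on $H\backslash U$. Then $\sum_j\dim V'/V'a_j\le\dim M_H$. By the proof of Theorem~\ref{T1}(a), this is $O([U:H]^{1-1/(1000d)})$. It remains to find such subgroups $H$ of index $O(\dim V)$.

If $V$ has finite image, then after an extension of scalars $V|_U$ is a sum of at most $[G:U]$ irreducible representations. As $U$ is pro-$p$, each of them is induced from a character of $p$-power order of a subgroup $H$ of index at most $\dim V$. This character has trivial reduction, as required.

Let $V$ be algebraic, with highest weight $\lambda$ and highest weight vector $x$. Let $\mathcal V$ be the lattice generated by $x$ under $U$, and let $H\le U$ be the stabilizer of the image of $x$ in $\mathcal V/p\mathcal V$. Then $H$ contains the intersections of $U$ with the maximal torus and with the positive root groups. For a positive root $\alpha$, let $u\in U$ be a fixed nontrivial element of the root group of $-\alpha$. The operator $(u-1)^m$ kills $x$ when $m>\langle\lambda,\alpha^\vee\rangle$. So $u^{p^a}\in H$ as soon as $p^a>\langle\lambda,\alpha^\vee\rangle$. By the inclusions in~\eqref{eq:red} and Weyl's dimension formula,
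\[
[U:H]\le C\prod_{\alpha>0}\bigl(\langle\lambda,\alpha^\vee\rangle+1\bigr)=O(\dim V).
\]
This completes the proof.\qed

\section{Lower bounds}\label{sec:lower}

Let $G$ be given, and let $\gamma_1,\dots,\gamma_s$ be nontrivial elements of $U$. Let $\Gamma$ be free on a finite set of topological generators of $G$ that contains them. To the corresponding wedge of circles add $2$-spheres $S_1,\dots,S_s$, and attach a $3$-cell along each class $(\gamma_j-1)[S_j]$. The resulting complex has $\beta_2=0$ and
\[
E_2(H)=b_2(X_H;R)=\sum_j\bigl|H\backslash G/\langle\gamma_j\rangle\bigr|.
\]

If $H\supset G_i$, every orbit of $\gamma_j$ on $H\backslash G$ has at most $p^i$ points. Thus $E_2(H)\ge[G:H]\,p^{-i}$. Taking $H=G_i$ shows that the saving in Theorem~\ref{T1}(a) cannot exceed $1/d$. Taking $H=LG_i$ shows that $\delta$ cannot exceed $1$ in Theorem~\ref{T3}.

If the Lie algebra of $L$ contains a nonzero ideal, choose $\gamma_1$ in the exponential of that ideal and so close to $1$ that all its $U$-conjugates lie in $L$. Then $E_2(LG_i)\ge C^{-1}[G:LG_i]$. So the hypothesis of Theorem~\ref{T3} is necessary.

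\begin{proof}[Proof of the lower bound in Theorem~\ref{T2}]
Put $\rho=\rho(H)$, and let $\alpha$ be an automorphism as in its definition. If $\fL$ is not split, then $\operatorname{Aut}(\fL)$ is compact. So $H\supset G_{\rho+c}$, and the bound above suffices.

Let $\fL=\mathfrak{sl}_2(\Q_p)$, with standard basis $x_+,x_0,x_-$. Put $\fg_0=\mathfrak{sl}_2(\Z_p)$ and $\mathcal K=\mathrm{PGL}_2(\Z_p)$. Choose an open subgroup $U'\le U$ with $\Ad(U')\subset\mathcal K$. Let $g_1,\dots,g_s$ represent the finitely many cosets in $\Ad(U')\backslash\mathcal K$. Put $\gamma_j=\exp(p^cg_jx_+)$, with $c$ large and fixed.

By the Cartan decomposition, $\alpha(\fg_0)=g_0\langle p^{-t}x_+,x_0,p^tx_-\rangle$ for some $g_0\in\mathcal K$ and $t\ge0$. Since $p^\rho\alpha(\fg)\subset\fg$, we have $t\le\rho+O(1)$. If $g\in\mathcal K$ is such that $g_0^{-1}g$ is upper triangular modulo $p^t$, then $gx_+\in p^t\alpha(\fg_0)$. These $g$ have measure at least $p^{-t}/2$.

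Hence, for some $j$, the elements $u\in U'$ with $\Ad(u)g_jx_+\in p^t\alpha(\fg_0)$ have measure at least $C^{-1}p^{-t}$. For such $u$, the orbit of $Hu$ under $\gamma_j$ has $O(p^{\rho-t})$ points. So $\gamma_j$ has at least $C^{-1}[G:H]\,p^{-\rho}$ orbits on $H\backslash G$.
\end{proof}

For subgroups of type $\Gamma_0(p^i)$ we have $\rho=i/2+O(1)$. This shows that $\delta$ cannot exceed $1/2$ in the case $r=2$ of Theorem~\ref{T3}.

\begin{thebibliography}{99}

\bibitem{AB}
K.~Ardakov and K.~A. Brown.
Primeness, semiprimeness and localisation in Iwasawa algebras.
\emph{Trans. Amer. Math. Soc.}, 359:1499--1515, 2007.

\bibitem{Arsovski}
B.~Arsovski.
The $p$-adic Kakeya conjecture.
\emph{J. Amer. Math. Soc.}, 37:69--80, 2024.

\bibitem{BLLS}
N.~Bergeron, P.~Linnell, W.~L\"uck, and R.~Sauer.
On the growth of Betti numbers in $p$-adic analytic towers.
\emph{Groups Geom. Dyn.}, 8(2):311--329, 2014.

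\bibitem{CE}
F.~Calegari and M.~Emerton.
Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms.
\emph{Ann. of Math. (2)}, 170(3):1437--1446, 2009.

\bibitem{DDMS}
J.~D. Dixon, M.~P.~F. du~Sautoy, A.~Mann, and D.~Segal.
\emph{Analytic pro-$p$ groups}.
Cambridge University Press, second edition, 1999.

\bibitem{Farber}
M.~Farber.
Geometry of growth: approximation theorems for $L^2$ invariants.
\emph{Math. Ann.}, 311:335--375, 1998.

\bibitem{FL}
T.~Finis and E.~Lapid.
An approximation principle for congruence subgroups.
arXiv:1308.3604.

\bibitem{Fu}
W.~Fu.
Sharp bounds on multiplicities of Bianchi modular forms.
\emph{Ann. of Math. (2)}, 200, 2024.

\bibitem{GS}
L.~Guerrero S\'anchez and H.~Souza.
Asymptotics of rational representations for algebraic groups.
arXiv:2405.17360.

\bibitem{Harris}
M.~Harris.
$p$-adic representations arising from descent on abelian varieties.
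\emph{Compositio Math.}, 39(2):177--245, 1979. Correction: 121(1):105--108, 2000.

\bibitem{Howe}
R.~Howe.
Kirillov theory for compact $p$-adic groups.
\emph{Pacific J. Math.}, 73:365--381, 1977.

\bibitem{Hu}
Y.~Hu.
Multiplicities of cohomological automorphic forms on $\GL_2$ and mod $p$ representations of $\GL_2(\Q_p)$.
\emph{J. Eur. Math. Soc.}, 23:3625--3678, 2021.

\bibitem{Marshall}
S.~Marshall.
Bounds for the multiplicities of cohomological automorphic forms on $\GL_2$.
\emph{Ann. of Math. (2)}, 175(3):1629--1651, 2012.

\bibitem{Marshall3}
S.~Marshall.
Bounds for the number of cohomological automorphic representations of $\GL_3/\Q$ in the weight aspect.
arXiv:1812.03134.

\bibitem{OMeara}
O.~T. O'Meara.
\emph{Introduction to quadratic forms}.
Springer, 1963.

\bibitem{Zehavi}
S.~Zehavi.
The Chabauty--Kim dimension inequality via noncommutative Iwasawa theory.
arXiv:2611.18218.

\end{thebibliography}

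\end{document}
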